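\documentclass[reqno,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\M}{\mathcal{M}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\one}{\mathbf{1}_\omega}
\newcommand{\veps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assum}{Assumption}
\numberwithin{equation}{section}

\begin{document}

\title{Control of the semilinear hinged plate equation without analyticity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{93B05, 93D20, 35B60, 35L75}
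\keywords{semilinear plate equation, exact controllability, dither, unique continuation, stabilization}

\begin{abstract}
We study semilinear hinged plates on a compact manifold of dimension at most three. For every $C^1$ nonlinearity with coercive energy, whatever its growth, we prove that the equation is semiglobally exactly controllable from an open set if and only if the linear Schr\"odinger equation is observable from that set. This removes the analyticity hypothesis from a theorem of Loyola. The control sends a random high-frequency wave through the plate, which replaces the nonlinearity by a Gaussian average, and a quantitative unique continuation estimate is then applied to the averaged equation. We also extend unique continuation and exponential stabilization from analytic to Gevrey-$2$ nonlinearities. Examples with analytic defocusing nonlinearities show that the control time cannot in general be taken small, and that the decay need not be uniform in the energy.
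\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Throughout, $(\M,g)$ is a smooth Riemannian manifold of dimension $d\le3$, compact and connected, with or without boundary. We study the equation
\begin{equation}\label{eq:nlp}
\left\{\begin{array}{rl}
\partial_t^2u+\Delta_g^2u+\beta u+f(x,u)=p&\text{in }(0,T)\times\M,\\
u=\Delta_gu=0&\text{on }(0,T)\times\partial\M,
\end{array}\right.
\end{equation}
where $\beta\ge0$, and $\beta>0$ if $\partial\M=\emptyset$. The force $p$ will be zero, a damping or a control. The state $U=(u,\partial_tu)$ lies in $X=H_D^2\times L^2(\M)$, where $H_D^2=H^2\cap H^1_0(\M)$. We always suppose that $f$ and $f'=\partial_sf$ are continuous on $\M\times\R$. The energy is
\[
E(U)=\frac12\int_\M\big(|\partial_tu|^2+|\Delta_gu|^2+\beta u^2\big)dx+\int_\M V(x,u)\,dx,\qquad V(x,s)=\int_0^sf(x,r)\,dr.
\]
The damping and the control act on a nonempty open set $\omega\subset\M$. The relevant condition on this set is the following.

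\begin{assum}\label{obs}
There are $T_0,C>0$ such that the Dirichlet Schr\"odinger group satisfies
\[
\norm{v}_{L^2(\M)}^2\le C\int_0^{T_0}\norm{e^{it\Delta_g}v}_{L^2(\omega)}^2dt\qquad\text{for all }v\in L^2(\M).
\]
\end{assum}

It holds for every $T_0>0$ under the geometric control condition \cite{Leb92}, for all $\omega$ on the standard torus \cite{Jaf90,AM14} or on an Anosov surface \cite{DJN22}, and for all $\omega$ meeting the boundary of a disk \cite{ALM16}.

Under Assumption \ref{obs}, Loyola \cite{Loy25} proved unique continuation, semiglobal stabilization and semiglobal exact controllability for \eqref{eq:nlp}. All three results require $f$ to be smooth in $x$ and real analytic in $s$. Our principal result, Theorem \ref{thm:control}, shows that controllability needs none of this regularity, and that it is equivalent to Assumption \ref{obs}. In the other two results we lower analyticity to Gevrey regularity.

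\subsection{Main results}
\subsubsection{Unique continuation property}
We call $f$ \emph{Gevrey-$2$} if it is smooth in $s$ and, for every $R>0$, there is $C_R$ such that
\begin{equation}\label{gevrey}
|\partial_s^kf(x,s)|\le C_R^{k+1}(k!)^2\qquad(x\in\M,\ |s|\le R,\ k\ge0).
\end{equation}
We call $f$ \emph{defocusing} if $sf(x,s)\ge0$ everywhere. An \emph{equilibrium} is a time-independent solution of \eqref{eq:nlp} with $p=0$.

\begin{theorem}\label{thm:ucp}
Let $f$ be Gevrey-$2$, let Assumption \ref{obs} hold, and let $T>T_0$. If $U\in C([0,T],X)$ solves \eqref{eq:nlp} with $p=0$ and $\partial_tu=0$ on $(0,T)\times\omega$, then $u$ is an equilibrium. If $f$ is also defocusing, then $u=0$.
\end{theorem}

This contains \cite[Theorem 1.1]{Loy25}, where $f$ is analytic, $f(\cdot,0)$ vanishes on $\partial\M$, and $\partial_tu$ vanishes on a neighborhood of $\overline\omega$.

\subsubsection{Semiglobal stabilization}
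Let $\gamma\in L^\infty(\M)$ satisfy $\gamma\ge\gamma_0>0$ on $\omega$. The \emph{damped equation} is \eqref{eq:nlp} with $p=-\gamma^2\partial_tu$.

\begin{theorem}\label{thm:stab}
Let $f$ be Gevrey-$2$ and defocusing, and let Assumption \ref{obs} hold. There is $\kappa>0$ and, for every $E_0>0$, a constant $C(E_0)$ such that the solutions of the damped equation with $E(U(0))\le E_0$ satisfy
\[
E(U(t))\le C(E_0)e^{-\kappa t}E(U(0)),\qquad t\ge0.
\]
\end{theorem}

It is asked in \cite[Section 1.1.2]{Loy25} whether the constant can be chosen independently of the size of the data. In general it cannot, even for a cubic nonlinearity.

\begin{proposition}\label{prop:nonunif}
Suppose that $\gamma$ vanishes on a nonempty open set. There is a nonnegative $k\in C^\infty(\M)$ such that, for the damped equation with $f(x,s)=k(x)s^3$,
\[
\sup_{U(0)\neq0}\frac{E(U(t))}{E(U(0))}=1\qquad\text{for every }t\ge0.
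\]
\end{proposition}

\subsubsection{Controllability}
We say that $U_0$ \emph{can be steered to $U_1$ in time $T$} if, for some $h\in L^\infty((0,T),L^2(\M))$, the solution of \eqref{eq:nlp} with $p=\one h$ and $U(0)=U_0$ satisfies $U(T)=U_1$. We write $U_0\leadsto U_1$ if this holds for some $T$. Let $\mu_1>0$ be the lowest eigenvalue of the hinged operator $\Delta_g^2+\beta$. Our only further hypothesis on $f$ is the coercivity condition
\begin{equation}\label{coercive}
V(x,s)\ge-\tfrac{\mu}{2}s^2-C\quad\text{on }\M\times\R,\qquad\text{for some }\mu<\mu_1\text{ and }C>0.
\end{equation}

\begin{theorem}\label{thm:control}
Let $f$ and $\partial_sf$ be continuous, assume \eqref{coercive}, and let $\omega\subset\M$ be open and nonempty. The following are equivalent.
\begin{enumerate}
\item[(i)] Assumption \ref{obs} holds.
\item[(ii)] For every bounded set $\mathbb B\subset X$ there is $T_{\mathbb B}$ such that every $U_0\in\mathbb B$ can be steered to every $U_1\in\mathbb B$ in every time $T\ge T_{\mathbb B}$.
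\item[(iii)] $0\leadsto U_1$ for every $U_1\in X$.
\end{enumerate}
\end{theorem}

In \cite[Theorem 1.3]{Loy25}, semiglobal controllability is deduced from (i) when $f$ is analytic, $f(\cdot,0)$ vanishes on $\partial\M$ and $sf(x,s)\ge0$ for large $|s|$, with controls acting on a neighborhood of $\overline\omega$. That sign condition implies \eqref{coercive} with $\mu=0$. Our proof also covers the nonsmooth suspension bridge nonlinearity of \cite{LM90}; see Remark \ref{rk:bridge}.

One might hope to replace $T_{\mathbb B}$ by any $T>T_0$, as for the linear plate, or to allow any $\mu$ in \eqref{coercive}, which suffices for global existence. Both statements are false.

\begin{proposition}\label{prop:obstruction}
Suppose that $\overline\omega\ne\M$. There are $\lambda>0$ and a defocusing $f\in C^\infty(\M\times\R)$, of the form $a(x)(e^s-1)+b(x)(1-e^{-s})$, such that:
\begin{enumerate}
\item[(a)] the states to which $0$ can be steered in time at most $\pi/\lambda$ lie in a closed half-space of $X$;
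\item[(b)] for the nonlinearity $f(x,s)-(\lambda^2+1)s$, some states cannot be steered to $0$ in any time.
\end{enumerate}
\end{proposition}

Let us describe the proof of Theorem \ref{thm:control}. The strategy of Joly and Laurent \cite{JL14}, used in \cite{Loy25}, lets a damping drive the state to an equilibrium. It depends on unique continuation, which is not available for our $f$. We instead use the control to create a Gaussian random wave $w$ of variance $\sigma^2$ and frequency about $\nu^{-1/2}$. The remainder $u-w$ then sees the convolution of $f$ with a Gaussian, which is analytic. We damp $u-w$ until it is close to an equilibrium, and then remove $w$.

The difficulty is that $w$ has peaks of height $\sigma\sqrt{\log(1/\nu)}$. Since $f$ may grow arbitrarily fast, these must stay bounded. This restricts us to $\nu=e^{-R/\sigma^2}$ with $R$ fixed, and the averaging error is a power of $\nu$. Proposition \ref{prop:quant} shows that unique continuation for the averaged equation tolerates errors of size $e^{-C_*/\sigma^2}$, where $C_*$ does not depend on $R$. The two requirements are therefore compatible for large $R$.

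\subsubsection{Earlier work and further comments}
Large-data controllability of nonlinear plates was obtained in \cite{Zha01,ET15} under geometric conditions of multiplier type. The use of analyticity in time to reach the geometries of the linear theory goes back to Joly and Laurent \cite{JL13}, who built on Hale and Raugel \cite{HR03}. Its finite-time form is due to Laurent and Loyola \cite{LL24}; see also the survey \cite{LL26}. Lemma \ref{lem:ode} is a variant of their argument which needs no splitting of frequencies and allows error terms. Theorems \ref{thm:ucp} and \ref{thm:stab} rely, like \cite{Loy25}, on a linear theorem of Filippas, Laurent and L\'eautaud \cite{FLL24}. Theorem \ref{thm:control} does not use it.

Smoothing a nonlinearity by a rapidly oscillating signal, or \emph{dither}, is a classical device in feedback theory \cite{ZS76}. Logarithmic bounds for random waves on manifolds are also well known \cite{BL13}. We are not aware of an earlier use of these ideas as a substitute for unique continuation.

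We do not know whether \eqref{gevrey} can be weakened in Theorems \ref{thm:ucp} and \ref{thm:stab}, nor whether a single large control time works for all data. The coefficient $k$ in Proposition \ref{prop:nonunif} vanishes on a ball, and we do not settle uniform decay for $k>0$.

\subsection{Outline of the article}
Section \ref{sec:pre} collects the linear tools. Section \ref{sec:ucp} proves Theorem \ref{thm:ucp} and the quantitative unique continuation estimate. Section \ref{sec:stab} treats the damped equation. Section \ref{sec:control} proves Theorem \ref{thm:control} and Proposition \ref{prop:obstruction}.

\section{Preliminaries}\label{sec:pre}

\subsection{Functional setting}
We write $\norm{\cdot}$ for the norm of $L^2(\M)$ and $f(u)$ for $f(\cdot,u)$. Let $A_0=-\Delta_g$, with domain $H_D^2$, eigenvalues $\lambda_i$ and real orthonormal eigenfunctions $\varphi_i$. Set
\[
L=A_0^2+\beta,\qquad P=\partial_t^2+L,\qquad \bA(u,v)=(v,-Lu),\qquad \iota(u,v)=(u,-v).
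\]
Let $H_D^r$ be the scale of spaces with norms $\norm{L^{r/4}\cdot}$, and let $X^r=H_D^{2+2r}\times H_D^{2r}$. Thus $X^0=X$, $X^1=D(\bA)$, and $X^{-1}$ is the dual of $X^1$ with pivot $X$. The group $e^{t\bA}$ is unitary on each $X^r$. A capital letter denotes the state of the corresponding function, as in $Z=(z,\partial_tz)$.

Since $d\le3$, we have
\begin{equation}\label{agmon}
\norm{u}_{L^\infty}\le C\norm{u}^{1-d/4}\norm{u}_{H_D^2}^{d/4},\qquad \norm{u}_{C^{1/2}(\M)}\le C\norm{u}_{H^2_D}.
\end{equation}
Consequently, with a constant independent of the interval $I$,
\begin{equation}\label{holder}
\norm{u}_{C^{1/4}(I\times\M)}\le C\norm{U}_{L^\infty(I,X)}.
\end{equation}
Since $\sqrt L-A_0$ is compact,
\begin{equation}\label{sqrt}
v_n\rightharpoonup0\text{ in }L^2\quad\Longrightarrow\quad\norm{(e^{it\sqrt L}-e^{itA_0})v_n}\to0\ \text{ locally uniformly in }t.
\end{equation}

The map $u\mapsto f(u)$ from $H^2_D$ to $L^2$ is compact, and Lipschitz on bounded sets. Hence \eqref{eq:nlp} is locally well posed in $X$ for $p\in L^1_tL^2_x$, and $\frac{d}{dt}E(U)=\int_\M p\,\partial_tu$. Under \eqref{coercive} we have $E(U)\ge c\norm{U}_X^2-C$. Controlled and damped solutions are then global forward in time and depend continuously on the data, as in \cite[Section 2.1]{Loy25}. By time reversal, $U_0$ can be steered to $U_1$ in time $T$ if and only if $\iota U_1$ can be steered to $\iota U_0$ in time $T$.

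\subsection{An elliptic Carleman estimate}
Fix a small ball $\omega_0\Subset\omega\cap\operatorname{Int}\M$. The global Carleman estimate for the Dirichlet Laplacian \cite{FI96,LLR22} provides a nonnegative $\psi\in C^\infty(\M)$ and $C>0$ such that, for all large $\tau$,
\[
\tau^{3/2}\norm{e^{\tau\psi}v}\le C\norm{e^{\tau\psi}\Delta_gv}+C\tau^{3/2}\norm{e^{\tau\psi}v}_{L^2(\omega_0)},\qquad v\in H_D^2.
\]
Apply it to $v$ and to $\Delta_gv$, and absorb the terms of order zero. For complex $q$ with $\norm{q}_{L^\infty}\le K$ and $\tau\ge\tau_0(K)$, we obtain
\begin{equation}\label{carleman}
\tau^3\norm{e^{\tau\psi}v}\le C\norm{e^{\tau\psi}(L+q)v}+e^{C\tau}\norm{v}_{H^2(\omega_0)},\qquad v\in H_D^4.
\end{equation}
In particular, no eigenfunction of $A_0$ or of $L+q$ vanishes on $\omega$.

\subsection{Linear observability}
The results of this subsection are essentially known \cite{BLR92,Leb92,DL09,EZ10}. We include proofs because we need them without enlarging $\omega$.

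\begin{lemma}\label{lem:cu}
Let $e^{tG}$ be a $C_0$-group on a complex Hilbert space, and let $\mathcal C$ be a bounded operator into $L^2(\omega)$ whose kernel contains no eigenvector of $G$. Define $O_TZ=\mathcal Ce^{tG}Z\in L^2((0,T)\times\omega)$. Suppose that $\liminf\norm{O_{T'}Z_n}_{L^2}>0$ for every weakly null sequence of unit vectors $Z_n$. Then $O_T$ is bounded below for every $T>T'$.
\end{lemma}

\begin{proof}
For $t\ge T'$ the operator $O_t$ has closed range and a finite-dimensional kernel $N_t$. These kernels decrease with $t$, so they are constant on some nontrivial interval $[a,b]\subset(T',T)$. For $0\le t\le b-a$ we get $e^{tG}N_b\subset N_a=N_b$. If $N_b$ were nonzero, it would contain an eigenvector of $G$, which would lie in $\ker\mathcal C$. Hence $N_T\subset N_b=\{0\}$.
\end{proof}

\begin{proposition}\label{prop:lin}
Let Assumption \ref{obs} hold, let $T>T_0$, and let $q\in L^\infty(\M)$ be real. The solutions of $Pz+qz=0$ satisfy
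\begin{equation}\label{obs-weak}
\norm{Z(0)}_{X^{-1}}\le C\norm{z}_{L^2((0,T)\times\omega)}.
\end{equation}
If $q\ge0$, then every $z$ with $Z\in C([0,T],X)$ and $Pz\in L^2$ satisfies
\begin{equation}\label{obs-source}
\norm{Z}_{C([0,T],X)}\le C\norm{Pz+qz}_{L^2((0,T)\times\M)}+C\norm{\partial_tz}_{L^2((0,T)\times\omega)}.
\end{equation}
\end{proposition}

\begin{proof}
Take $T'\in(T_0,T)$ and $\chi\in C_c^\infty((0,T'),[0,1])$ equal to $1$ on an interval of length $T_0$. Let $Z_n(0)$ be a weakly null sequence of unit vectors in $X^{-1}$. The Duhamel term generated by $qz_n$ is weakly null and has bounded energy, so it tends to zero in $L^2$. By \eqref{sqrt},
\[
z_n=e^{itA_0}v_n^++e^{-itA_0}v_n^-+o(1)\quad\text{in }L^2((0,T')\times\M),
\]
where $v_n^\pm\rightharpoonup0$ and $\norm{v_n^+}^2+\norm{v_n^-}^2=\frac12$. In $\int\!\!\int_\omega\chi|z_n|^2$, the cross term is a sesquilinear form in $(v_n^+,v_n^-)$ whose matrix entries are bounded by $|\widehat\chi(\lambda_i+\lambda_j)|$. By Weyl's law it is Hilbert--Schmidt, so this term tends to zero. The sum of the two square terms is bounded below by Assumption \ref{obs} and complex conjugation. Lemma \ref{lem:cu} and \eqref{carleman} now give \eqref{obs-weak}.

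If $q\ge0$, then $\norm{(L+q)z(0)}_{H_D^{-2}}\ge\norm{z(0)}_{H_D^2}$. Applying \eqref{obs-weak} to $\partial_tz$ proves \eqref{obs-source} when $Pz+qz=0$. Duhamel's formula gives the general case.
\end{proof}

Let $\Pi(u,v)=(0,\one v)$ and $\A=\bA-\Pi$. The semigroup $e^{t\A}$ is contractive on $X$. Under Assumption \ref{obs}, estimate \eqref{obs-source} shows that it dissipates a fixed fraction of the energy in time $T$. Therefore
\begin{equation}\label{decay}
\norm{e^{t\A}}_{X\to X}\le Ce^{-ct},\qquad t\ge0.
\end{equation}

The next lemma will be used to switch a wave on and off while controlling its $L^2$ norm.

\begin{lemma}\label{lem:switch}
Let Assumption \ref{obs} hold and let $T>T_0$. There are linear operators $S(t)$, $0\le t\le T$, uniformly bounded on both $X$ and $X^{-1}$, such that $S(0)=\mathrm{Id}$, $S(T)=0$ and, for each $Z_0\in X$, the curve $S(t)Z_0$ is the state of a solution of $Pz=\one h$ with $h\in C([0,T],L^2)$.
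\end{lemma}

\begin{proof}
Take a nonnegative $\chi\in C_c^\infty(0,T)$ equal to $1$ on an interval longer than $T_0$, and set
\[
\Lambda_t=\int_t^T\chi(r)e^{-r\bA}\Pi e^{r\bA}dr,\qquad S(t)=e^{t\bA}\Lambda_t\Lambda_0^{-1}.
\]
Here $\Lambda_0$ is self-adjoint and coercive on $X$ by \eqref{obs-source}. The curve $Z=S(t)Z_0$ solves $Z'=\bA Z-\chi\Pi e^{t\bA}\Lambda_0^{-1}Z_0$, which has the required form.

The bounded operators $B$ on $X$ with $\norm{e^{-r\bA}Be^{r\bA}-B}_{X\to X}\le C|r|$ form a class stable under products, adjoints and inverses. They are bounded on $X^1$, as one sees by estimating $r^{-1}(e^{r\bA}-1)BZ$. The operators $\Lambda_t$ belong to this class uniformly in $t$, because $\chi\mathbf 1_{[t,T]}$ has uniformly bounded variation. Thus $S(t)^*$ is uniformly bounded on $X^1$, and $S(t)$ is uniformly bounded on $X^{-1}$.
\end{proof}

\section{Unique continuation and equilibria}\label{sec:ucp}

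In this section Assumption \ref{obs} holds and $T>T_0$. Fix $T_1\in(T_0,T)$, and put $I=[0,T_1]$ and $\mathcal B=C(I,X)$.

\subsection{An equation for time translates}
By \eqref{obs-source} on $I$, the state $Z\in\mathcal B$ is a bounded linear function of the pair $(Pz,\partial_tz|_\omega)\in L^2(I\times\M)\times L^2(I\times\omega)$. Extend this function to the closure of its domain, and by zero on the orthogonal complement. We obtain bounded operators $\mathcal L_1,\mathcal L_2$ with values in $\mathcal B$ such that
\begin{equation}\label{leftinv}
Z=\mathcal L_1(Pz)+\mathcal L_2(\partial_tz|_\omega).
\end{equation}

Let $F$ be a nonlinearity of class $C^1$ in $s$. We consider real solutions $U\in C([0,T],X)$ of
\begin{equation}\label{almost}
Pu+F(u)=p,\qquad \norm{p}_{L^2((0,T)\times\M)}+\norm{\partial_tu}_{L^2((0,T)\times\omega)}\le\veps.
\end{equation}
For $0\le r\le T-T_1$ let $\bU(r)=U(r+\cdot)|_I\in\mathcal B$. Define a vector field on $\mathcal B$ by
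\[
\G(a,b)=-\mathcal L_1\big(F'(a)b\big).
\]

\begin{lemma}\label{lem:ode}
With $C$ depending only on $\mathcal L_1$ and $\mathcal L_2$,
\[
\Big\|\bU(r)-\bU(0)-\int_0^r\G(\bU(r'))\,dr'\Big\|_{\mathcal B}\le C\veps.
\]
\end{lemma}

\begin{proof}
By \eqref{leftinv}, $\bU(r)=-\mathcal L_1F(u(r+\cdot))+O(\veps)$. The map $r\mapsto F(u(r+\cdot))\in L^2(I\times\M)$ is $C^1$, with derivative $(F'(u)\partial_tu)(r+\cdot)$.
\end{proof}

\subsection{Gevrey nonlinearities}
We use the following result of \cite{FLL24}, in the global form stated in \cite[Theorem 3.1]{Loy25}.

\begin{theorem}[Filippas--Laurent--L\'eautaud]\label{thm:fll}
Let $q:(0,T)\to L^\infty(\M)$ be of Gevrey class $2$. If $z\in H^1_{\rm loc}((0,T),H^3_{\rm loc}(\operatorname{Int}\M))$ solves $\partial_t^2z+\Delta_g^2z+qz=0$ and vanishes on $(0,T)\times\omega$, then $z=0$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:ucp}]
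Lemma \ref{lem:ode}, with $F=f$ and $\veps=0$, gives the differential equation $\bU'=\G(\bU)$ in the Banach space $\mathcal B$. By \eqref{gevrey} and \eqref{agmon}, the field $\G$ is smooth, and its $j$-th differential has norm at most $K^{j+1}(j!)^2$ along $\bU$, for some $K\ge1$. In particular $\bU$ is smooth.

Fix $n\ge1$. For $j\le n$ the last bound is at most $K(Kn)^jj!$, which is the $j$-th derivative at $0$ of $\alpha\mapsto K/(1-Kn\alpha)$. The solution of $\alpha'=K/(1-Kn\alpha)$ with $\alpha(0)=0$ is
\[
\alpha(r)=\frac{1-\sqrt{1-2K^2nr}}{Kn}.
\]
Fa\`a di Bruno's formula and induction give $\norm{\bU^{(k)}(r)}_{\mathcal B}\le\alpha^{(k)}(0)$ for $1\le k\le n$. Hence
\[
\norm{\bU^{(n)}(r)}_{\mathcal B}\le n!\,(2K^2n)^n\le(2eK^2)^n(n!)^2.
\]
So $U:(0,T)\to X$ is of Gevrey class $2$, and by composition so is $f'(u):(0,T)\to L^\infty(\M)$.

The function $z=\partial_tu$ solves $Lz=-\partial_t^2z-f'(u)z$, and is therefore smooth in time with values in $H_D^4$. Theorem \ref{thm:fll} gives $z=0$. If $f$ is defocusing, the identity $\norm{u}_{H^2_D}^2+\int_\M uf(u)=0$ forces $u=0$.
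\end{proof}

\subsection{A quantitative estimate}
We now treat nonlinearities that are holomorphic in a thin strip, keeping track of its width.

\begin{proposition}\label{prop:quant}
Given $R_0,K>0$, there are $C_*\ge1$ and $\sigma_*>0$ with the following property for $0<\sigma<\sigma_*$. Let $F(x,s)$ be continuous, and holomorphic in $s$, on
\[
\M\times D_\sigma,\qquad D_\sigma=\{s\in\mathbb C:|\operatorname{Re}s|<R_0+1,\ |\operatorname{Im}s|<\sigma\},
\]
with $|F|+|F'|\le K$. Let $u$ satisfy \eqref{almost} with $\veps=e^{-C_*/\sigma^2}$, and suppose that $\norm{U(t)}_X+\norm{u(t)}_{L^\infty}\le R_0$ on $[0,T]$. Then $\norm{\partial_tu(t)}_{H_D^{-2}}\le\sigma$ for all $t\in I$.
\end{proposition}

\begin{proof}
The constants below, and the smallness required of $\sigma$, do not depend on $F$, $u$ or $C_*\ge1$.

\smallskip\noindent\emph{Step 1. Holomorphic approximation.}
In the complexification of $\mathcal B$, the field $\G$ is holomorphic and bounded by $C$ on a ball of radius $2c\sigma$ about $\bU(0)$. By Cauchy's estimate it is $C/\sigma$-Lipschitz on the ball of radius $c\sigma$. Let $\rho=c'\sigma$ with $c'$ small. Picard iteration gives a holomorphic solution of
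\[
\widetilde\bU'=\G(\widetilde\bU),\qquad\widetilde\bU(0)=\bU(0),
\]
near the disk $|r|\le4\rho$, with values in the smaller ball. By Lemma \ref{lem:ode}, $\bU(r)$ also lies in that ball for $0\le r\le4\rho$. Gronwall's lemma then gives $\norm{\widetilde\bU(r)-\bU(r)}_{\mathcal B}\le C\veps$ on $[0,4\rho]$.

Fix $t\in I$, and let $y(r)\in H_D^2$ be the first component of $\widetilde\bU(r)$ evaluated at $t$. The map $y$ is holomorphic and bounded by $C$ on the disk, each function $y(r)$ takes values in $D_\sigma$, and
\begin{equation}\label{close}
\norm{y(r)-u(t+r)}_{H_D^2}\le C\veps,\qquad0\le r\le4\rho.
\end{equation}

\smallskip\noindent\emph{Step 2. The equation at complex times.}
Define
\begin{align*}
Q(r)&=y(r)-u(t)-r\,\partial_tu(t)+\int_0^r(r-r')\big(Ly(r')+F(y(r'))\big)dr'\in H_D^{-2},\\
Q_0(r)&=(y(r)-u(t))|_\omega\in L^2(\omega).
\end{align*}
Both are holomorphic and bounded by $C$ on $|r|\le4\rho$. By \eqref{almost} and \eqref{close}, both are $O(\veps)$ on $[0,4\rho]$. The two-constants theorem, in the disk slit along this segment, shows that they are $O(\veps^\theta)$ on $|r|\le3\rho$, with an absolute constant $\theta\in(0,1)$. Their derivatives of order at most five are thus $O(\rho^{-5}\veps^\theta)$ on $|r|\le2\rho$.

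Set $\zeta=y'-L^{-1}Q'''$. Since $Q'''=y'''+Ly'+F'(y)y'$, we have
\[
L\zeta=-y'''-F'(y)y',\qquad \zeta''+(L+F'(y))\zeta=-(\partial_r^2+F'(y))L^{-1}Q'''.
\]
On $|r|\le2\rho$, the first identity gives $\norm{\zeta}_{H_D^4}\le C\rho^{-3}$. Since $y'|_\omega=Q_0'$, we also have $\norm{\zeta}_{L^2(\omega)}\le C\rho^{-5}\veps^\theta$. Interpolating on $\omega_0$ and using the second identity, we find for small $\sigma$
\begin{equation}\label{residual}
\norm{\zeta''+(L+F'(y))\zeta}+\norm{\zeta}_{H^2(\omega_0)}\le\veps^{\theta/3},\qquad|r|\le2\rho.
\end{equation}

\smallskip\noindent\emph{Step 3. Iteration of the elliptic estimate.}
Let $\tau\ge\sigma^{-2}$ and $N(a)=\max_{|r|\le a}\norm{e^{\tau\psi}\zeta(r)}$. Apply \eqref{carleman} to $\zeta(r)$ with $q=F'(y(r))$, use \eqref{residual}, and bound $\zeta''$ by Cauchy's estimate. For $a+\delta\le2\rho$ this gives
\[
\tau^3N(a)\le C\delta^{-2}N(a+\delta)+e^{C\tau}\veps^{\theta/3}.
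\]
Choose $\delta=(2C/\tau^3)^{1/2}$, which is less than $\rho$ for small $\sigma$. Then $N(a)\le\frac12N(a+\delta)+e^{C\tau}\veps^{\theta/3}$. Starting from $a=0$, this can be iterated at least $\rho/\delta$ times. Since $N(2\rho)\le C\rho^{-3}e^{C\tau}$, there are constants $c_1,C_1>0$ such that
\[
\norm{\zeta(0)}\le N(0)\le e^{C_1\tau}\big(e^{-c_1\sigma\tau^{3/2}}+\veps^{\theta/3}\big).
\]
Take $\tau=b\sigma^{-2}$, with $b\ge1$ and $c_1\sqrt b\ge C_1+1$. Then take $C_*=3(C_1+1)b/\theta$. We obtain $\norm{\zeta(0)}\le2e^{-\tau}$. The conclusion follows from $\partial_tu(t)=\zeta(0)+L^{-1}Q'''(0)-Q'(0)$.
\end{proof}

\section{Stabilization}\label{sec:stab}

\subsection{Exponential decay}
We follow the compactness-uniqueness scheme of \cite{DLZ03,Loy25}.

\begin{proof}[Proof of Theorem \ref{thm:stab}]
Fix $T>T_0$. On $\{E\le E_0\}$ the energy is comparable to $\norm{U}_X^2$. We claim that, for data in this set,
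\begin{equation}\label{nlobs}
E(U(0))\le C\norm{\gamma\partial_tu}_{L^2((0,T)\times\M)}^2.
\end{equation}
Otherwise there are nonzero solutions $u_n$ of energy at most $E_0$ with $\norm{\gamma\partial_tu_n}_{L^2}=o(\norm{U_n(0)}_X)$. After extraction, $U_n(0)$ converges weakly and, by \eqref{holder}, $u_n$ converges uniformly to some $u$. Passing to the limit in Duhamel's formula, we see that $U\in C([0,T],X)$ solves the undamped equation, with $\partial_tu=0$ on $(0,T)\times\omega$. By Theorem \ref{thm:ucp}, $u=0$.

Put $q=f'(\cdot,0)\ge0$. As $u_n\to0$ uniformly, we have $Pu_n+qu_n=-\gamma^2\partial_tu_n+o(1)u_n$. Estimate \eqref{obs-source} gives $\norm{U_n}_{C([0,T],X)}=o(\norm{U_n}_{C([0,T],X)})$, a contradiction.

By \eqref{nlobs}, the energy loses a fixed fraction of its value on each interval of length $T$. After a time depending only on $E_0$ it is at most $1$. We may therefore take for $\kappa$ the rate obtained with $E_0=1$.
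\end{proof}

\subsection{Failure of uniform decay}
At large amplitude, the region $\{k>0\}$ clamps the plate.

\begin{proof}[Proof of Proposition \ref{prop:nonunif}]
Let $B\Subset\operatorname{Int}\M$ be a small geodesic ball on which $\gamma=0$, and let $k\ge0$ be smooth with zero set $\overline B$. Take $\phi\in C_c^\infty(B)$ with $\norm{\phi}=1$. Let $u_n$ be the damped solution with data $(0,n\phi)$, and put $z_n=u_n/n$. Then
\[
\frac{E(U_n(t))}{E(U_n(0))}=\norm{Z_n(t)}_X^2+\frac{n^2}{2}\int_\M kz_n^4\,dx\le1.
\]
A subsequence of $Z_n$ converges weakly-$*$ in $L^\infty(\R_+,X)$ to some $Z$, and $z$ vanishes outside $\overline B$. Hence $z\in L^\infty(\R_+,H_0^2(B))$. Inside $B$ each $z_n$ solves the free linear equation with data $(0,\phi)$. Thus $z$ is the unique finite-energy solution of the clamped plate equation in $B$ with these data, and $\norm{Z(t)}_X=1$ for all $t$. Monotonicity of the energy and lower semicontinuity give
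\[
\liminf_n\frac{E(U_n(t))}{E(U_n(0))}\ge\liminf_n\int_t^{t+1}\norm{Z_n(r)}_X^2dr\ge1.\qedhere
\]
\end{proof}

\section{Semiglobal controllability}\label{sec:control}

In Sections \ref{s:local}--\ref{s:approach} we assume \eqref{coercive} and Assumption \ref{obs}, and keep $T>T_1>T_0$ and $I=[0,T_1]$ fixed.

\subsection{Local controllability}\label{s:local}

\begin{lemma}\label{lem:local}
If $e$ is an equilibrium, every state in some neighborhood of $(e,0)$ can be steered to $(e,0)$ in time $T$.
\end{lemma}

\begin{proof}
This is the usual perturbation argument \cite{Zua90}. Let $q=f'(e)$ and $\mathcal N(z)=f(e+z)-f(e)-qz$. Then
\begin{equation}\label{strict}
\norm{\mathcal N(z_1)-\mathcal N(z_2)}\le o(1)\norm{z_1-z_2}_{L^\infty}\quad\text{as }\norm{z_1}_{L^\infty}+\norm{z_2}_{L^\infty}\to0.
\end{equation}
By \eqref{obs-weak} and the Hilbert uniqueness method, there is a bounded linear map $(Z_0,p)\mapsto(Z,h)$, from $X\times L^2((0,T)\times\M)$ to $C([0,T],X\times L^2)$, such that
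\[
Pz+qz=p+\one h,\qquad Z(0)=Z_0,\qquad Z(T)=0.
\]
For small $Z_0$, the contraction principle and \eqref{strict} give a solution with $p=-\mathcal N(z)$. Then $u=e+z$ is the required trajectory.
\end{proof}

The main step is the following statement, proved in the next two subsections.

\begin{proposition}\label{prop:approach}
For every $U_0\in X$ there is an equilibrium $e$ such that $(e,0)$ belongs to the closure in $X$ of $\{U:U_0\leadsto U\}$.
\end{proposition}

\subsection{A random dither}
Fix $U_0$. The order in which the parameters are chosen matters. First choose $R_0$ so that
\begin{equation}\label{R0}
E(U)\le E(U_0)+1\quad\Longrightarrow\quad\norm{U}_X+\norm{u}_{L^\infty}\le R_0-1.
\end{equation}
Set $K=1+2\sup_{x\in\M,\,|s|\le R_0+2}(|f|+|f'|)$, and let $C_*$ be given by Proposition \ref{prop:quant}. Next comes a large number $R\ge2$, fixed in Lemma \ref{lem:dither}. Finally, $\sigma$ will tend to zero. Put
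\[
J=\lceil e^{3C_*/\sigma^2}\rceil,\qquad\nu=e^{-R/\sigma^2}.
\]
Constants $C$ may depend on $R$, but never on $\sigma$.

Let $\tilde f(x,s)=f(x,s)$ for $|s|\le R_0+R$, and extend $\tilde f$ continuously so that it is independent of $s$ on each of the two remaining half-lines. Thus $\tilde f$ is bounded, and Lipschitz in $s$. With $\xi$ a standard Gaussian variable, define
\[
F(x,s)=\E\,\tilde f(x,s+\sigma\xi).
\]
For real $s$ we have $|F-\tilde f|\le C\sigma$ and $|F'|\le C$. Moreover, $F$ is entire in $s$. An imaginary shift of size at most $\sigma$ multiplies the modulus of the Gaussian kernel by at most $e^{1/2}<2$. Hence, for fixed $R$ and small $\sigma$,
\begin{equation}\label{Fbound}
|F|+|F'|\le K-1+C\,\mathbb P(\sigma|\xi|>1)\le K\qquad\text{on }\M\times D_\sigma.
\end{equation}
So Proposition \ref{prop:quant} applies to $F$ with a constant $C_*$ independent of $R$.

\begin{lemma}\label{lem:dither}
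One can fix $R>1080\,C_*$ so that the following holds for every $R_1>0$ and all sufficiently small $\sigma$. There are a finite-energy solution $w$ of $Pw=0$ and, for $0\le j<J$, finite-energy solutions $w_j$ of $Pw_j=\one h_j$ on $[-T,(j+1)T]$, with $h_j\in L^\infty_tL^2_x$, such that:
\begin{enumerate}
\item[(a)] $W_j$ vanishes at both endpoints, equals $W_0$ on $[-T,0]$, and equals $W$ on $[0,jT]$;
\item[(b)] $\norm{w(t)}\le\sigma^{1/2}$, $\norm{w_j(t)}\le\sigma^{1/2}$ and $\norm{w_j(t)}_{L^\infty}\le R$ for all $j$ and $t$;
\item[(c)] $\int_0^{JT}D(t)\,dt\le\nu^{1/40}$, where
\[
D(t)=\sup\big\{\norm{\tilde f(y+w(t))-F(y)}_{H_D^{-2}}:\ \norm{y}_{H_D^2}\le R_1\big\}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1. Construction.}
Let $(Z_k)$ enumerate the orthonormal basis $(\varphi_i,0)$, $(0,L^{1/2}\varphi_i)$ of $X^{-1}$. With independent standard Gaussian variables $\xi_k$, set
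\[
W(0)=a\sum_k\xi_ke^{-\nu A_0/2}Z_k,\qquad a=\sigma(4\pi\nu)^{d/4},\qquad W(t)=e^{t\bA}W(0).
\]
Using Lemma \ref{lem:switch}, define
\[
W_j(t)=\begin{cases}\iota S(-t)\iota W(0),&-T\le t\le0,\\ W(t),&0\le t\le jT,\\ S(t-jT)W(jT),&jT\le t\le(j+1)T.\end{cases}
\]
Then (a) holds, and $W_j(t)=S_j(t)W(0)$ for deterministic operators $S_j(t)$ that are bounded on $X$ and $X^{-1}$, uniformly in $j$ and $t$. We show that (b) and (c) hold with probability tending to $1$ as $\sigma\to0$.

\smallskip\noindent\emph{Step 2. Size.}
Weyl's law gives $\E\norm{W(0)}_{X^{-1}}^2\le C\sigma^2$ and $\E\norm{W(0)}_X^2\le C\sigma^2\nu^{-2}$. By Markov's inequality, outside an event of probability $O(\sigma)$, the $L^2$ bounds in (b) hold and $\norm{W_j(t)}_X\le\nu^{-1}$ for all $j,t$. In that case \eqref{holder} shows that $w_j$ varies by at most $C\nu^{1/4}\le1$ between points of space-time at distance at most $\nu^5$.

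For fixed $(j,t,x)$, let $\Theta(Z)$ be the value at $x$ of the first component of $S_j(t)e^{-\nu A_0/2}Z$. If $\norm{Z}_{X^{-1}}\le1$, this component is $O(1)$ in $L^2$ and $O(\nu^{-1})$ in $H^2_D$. By \eqref{agmon}, the functional $\Theta$ has norm $O(\nu^{-d/4})$ on $X^{-1}$. Thus $w_j(t,x)=a\sum\xi_k\Theta(Z_k)$ is a centered Gaussian variable of variance at most $C_2\sigma^2$, where $C_2$ depends only on $\M,\beta,\omega,T$.

Choose a $\nu^5$-net in the domain of each $w_j$. These nets have at most $CJ^2\nu^{-20}$ points in total. The probability that $|w_j|>R-1$ at one of them is at most
\[
C\exp\Big(\frac{1}{\sigma^2}\Big[6C_*+20R-\frac{(R-1)^2}{2C_2}\Big]\Big).
\]
Fix $R>1080\,C_*$ so large that the bracket is negative. This proves the assertion about (b).

\smallskip\noindent\emph{Step 3. Averaging.}
For each $t$, the function $w(t)$ has the law of $a\sum_i\xi_ie^{-\nu\lambda_i/2}\varphi_i$. Its variance at $x$ is $\sigma^2m(x)$, where $m(x)=(4\pi\nu)^{d/2}H_\nu(x,x)$ and $H_\nu$ is the Dirichlet heat kernel. By the classical heat kernel asymptotics \cite{MS67}, $m$ is uniformly bounded, and $m=1+O(\nu)$ at distance at least $\nu^{1/4}$ from $\partial\M$. Hence $\norm{m-1}_{L^1}\le C\nu^{1/4}$.

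For a measurable set $\Omega\subset\M$ and $b\in\R$, put
\[
\Gamma_{\Omega,b}=\int_\Omega\big(\tilde f(x,b+w(t,x))-F(x,b)\big)dx.
\]
As $\tilde f$ is Lipschitz, $|\E\Gamma_{\Omega,b}|\le C\norm{\sqrt m-1}_{L^1}\le C\nu^{1/4}$. As a function of the Gaussian coordinates, $\Gamma_{\Omega,b}$ is $Ca$-Lipschitz for the $\ell^2$ distance. The Gaussian Poincar\'e inequality therefore bounds its variance by $Ca^2\le C\nu^{1/2}$. Altogether, $\E|\Gamma_{\Omega,b}|\le C\nu^{1/4}$.

Partition $\M$ into $O(\ell^{-3})$ sets $\Omega$ of diameter at most $\ell$. By \eqref{agmon}, a function $y$ with $\norm{y}_{H^2_D}\le R_1$ and a test function of norm one in $H^2_D$ are both bounded, and oscillate by $O(\ell^{1/2})$ on each $\Omega$. Replace them by constants on each $\Omega$, taking the value for $y$ in $\ell\mathbb Z$. This gives
\[
D(t)\le C\ell^{1/2}+C\sum_\Omega\ \sum_{b\in\ell\mathbb Z,\ |b|\le C}|\Gamma_{\Omega,b}|.
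\]
With $\ell=\nu^{1/18}$ we obtain $\E D(t)\le C\ell^{1/2}+C\ell^{-4}\nu^{1/4}\le C\nu^{1/36}$. By Markov's inequality, (c) fails with probability at most $CJ\nu^{1/360}$. This tends to zero because $R>1080\,C_*$.
\end{proof}

\subsection{Approaching an equilibrium}\label{s:approach}

\begin{proof}[Proof of Proposition \ref{prop:approach}]
We start at time $-T$. Given functions as in Lemma \ref{lem:dither}, let $y$ solve
\[
Y(-T)=U_0,\qquad
\begin{cases}Py+\tilde f(y+w_0)=0&\text{on }[-T,0],\\ Py+\one\partial_ty+\tilde f(y+w)=0&\text{on }[0,JT].\end{cases}
\]
Since $\tilde f$ is bounded, \eqref{decay} gives $\norm{Y(t)}_X\le R_1$ with $R_1$ independent of $\sigma$, $w$ and $w_0$. We apply Lemma \ref{lem:dither} with this $R_1$.

\smallskip\noindent\emph{Step 1. Switching on.}
The uncontrolled solution $U^\flat$ of \eqref{eq:nlp} with $U^\flat(-T)=U_0$ has energy $E(U_0)$. By \eqref{R0}, it also solves $Pu^\flat+\tilde f(u^\flat)=0$. Gronwall's lemma and Lemma \ref{lem:dither}(b) give $\norm{Y-U^\flat}_X\le C\sigma^{1/2}$ on $[-T,0]$. In particular $E(Y(0))=E(U_0)+o(1)$.

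\smallskip\noindent\emph{Step 2. Reduction to the averaged equation.}
On $[0,JT]$ let $G=\tilde f(y+w)-F(y)$. Then $\norm{G(t)}\le C\sigma^{1/2}$ and $\norm{G(t)}_{H_D^{-2}}\le D(t)$. Let $z$ solve $Pz+\one\partial_tz=-G$ with $Z(0)=0$. We claim that
\begin{equation}\label{zsmall}
\norm{Z(t)}_X\le C\sigma^{1/2},\qquad\norm{z(t)}\le\nu^{1/40}.
\end{equation}
The first bound follows from \eqref{decay}. For the second, note that $(0,-G)=\A(L^{-1}G,0)$, so
\[
Z(t)=\A\int_0^te^{(t-r)\A}(L^{-1}G(r),0)\,dr.
\]
Thus $z(t)$ is the second component of the integral. The norm of the integral in $X$ is at most $\int_0^tD(r)\,dr$, and Lemma \ref{lem:dither}(c) proves the claim.

The function $\bar y=y-z$ therefore satisfies
\begin{equation}\label{averaged}
P\bar y+\one\partial_t\bar y+F(\bar y)=\bar p,\qquad\bar p=F(\bar y)-F(y),\qquad\norm{\bar p(t)}\le C\nu^{1/40}.
\end{equation}

\smallskip\noindent\emph{Step 3. An interval with little dissipation.}
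As long as $\norm{\bar Y}_X+\norm{\bar y}_{L^\infty}\le R_0$, the energies of $\bar Y$ associated with $F$ and with $f$ differ by $O(\sigma)$. The energy identity for \eqref{averaged} then gives
\[
E(\bar Y(t))+\int_0^t\!\!\int_\omega|\partial_t\bar y|^2\le E(Y(0))+C\sigma+CJ\nu^{1/40}\le E(U_0)+1
\]
for small $\sigma$. By \eqref{R0} and continuity, $\norm{\bar Y}_X+\norm{\bar y}_{L^\infty}\le R_0-1$ on all of $[0,JT]$. Since $E$ is bounded below, there is $j=j(\sigma)<J$ such that
\[
\norm{\partial_t\bar y}_{L^2((jT,(j+1)T)\times\omega)}\le CJ^{-1/2}.
\]
Both $J^{-1/2}$ and $\nu^{1/40}$ are $o(e^{-C_*/\sigma^2})$. By \eqref{Fbound}, Proposition \ref{prop:quant} applies on this interval, with source $\bar p-\one\partial_t\bar y$. It gives $\norm{\partial_t\bar y}_{H_D^{-2}}\le\sigma$ on $jT+I$.

By \eqref{holder}, along a sequence $\sigma\to0$ the functions $\bar y(jT+\cdot)$ converge uniformly on $I\times\M$. The limit is a time-independent function $e\in H_D^2$ with $|e|\le R_0-1$. Passing to the limit in \eqref{averaged} shows that $Le+f(e)=0$, so $e$ is an equilibrium. Moreover,
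\[
P(\bar y-e)=f(e)-F(\bar y)+\bar p-\one\partial_t\bar y
\]
has $L^2$ norm on $(jT+I)\times\M$ tending to zero. Estimate \eqref{obs-source} yields $\bar Y(jT)\to(e,0)$ in $X$. By \eqref{zsmall}, also $Y(jT)\to(e,0)$.

\smallskip\noindent\emph{Step 4. Switching off.}
Keep $y$ up to time $jT$, and continue it on $[jT,(j+1)T]$ as the solution of $Py+\tilde f(y+w_j)=0$. By Gronwall's lemma, $\norm{Y-(e,0)}_X\to0$ uniformly on this last interval.

On the three successive intervals, $y$ is uniformly close to $u^\flat$, $\bar y$ and $e$, each of which is bounded by $R_0-1$. Hence $|y|\le R_0$ for small $\sigma$. The function $u=y+w_j$ then satisfies $|u|\le R_0+R$, so that $\tilde f(u)=f(u)$ and
\[
Pu+f(u)=\one\big(h_j-\mathbf 1_{[0,jT]}\partial_ty\big)\qquad\text{on }[-T,(j+1)T].
\]
This is an exact controlled trajectory of the original equation. Since $W_j$ vanishes at the endpoints, it starts at $U_0$ and ends at $Y((j+1)T)$, which tends to $(e,0)$.
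\end{proof}

\subsection{Proof of Theorem \ref{thm:control}}
The implication (ii)$\Rightarrow$(iii) is immediate.

\begin{proof}[Proof that {\rm(i)} implies {\rm(ii)}]
\emph{Step 1. Connecting the equilibria.}
The argument of \cite{JL14} uses the connectedness of an attractor. We use that of the set of states at rest. For an equilibrium $e$, let $\mathcal O_e=\{U:U\leadsto(e,0)\}$. If $U\in\mathcal O_e$, continuous dependence and Lemma \ref{lem:local} show that a whole neighborhood of $U$ can be steered to $(e,0)$ in a common time. In particular $\mathcal O_e$ is open. By Proposition \ref{prop:approach} and Lemma \ref{lem:local}, these sets cover $X$.

Suppose that $(u,0)\in\mathcal O_e\cap\mathcal O_{e'}$. Time reversal gives $(e,0)\leadsto(u,0)\leadsto(e',0)$, and likewise $(e',0)\leadsto(e,0)$. Thus $\mathcal O_e=\mathcal O_{e'}$. The distinct sets $\mathcal O_e$ therefore partition the connected space $H_D^2\times\{0\}$ into nonempty open subsets. Hence they all coincide, and $\mathcal O_e=X$.

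\smallskip\noindent\emph{Step 2. A common time.}
Fix an equilibrium $e$. For $U_0\in\mathbb B\cup\iota\mathbb B$, first use the control $h=-\partial_tu$. The trajectories stay in a bounded subset of $X$, so $f(u(t))$ stays in a compact subset of $L^2$. We have
\[
U(t)=e^{t\A}U_0-\int_0^te^{r\A}\big(0,f(u(t-r))\big)dr.
\]
All these integrals lie in one compact set $\mathcal K\subset X$. Indeed, the parts with $r\le n$ lie in the closed convex hull of a compact set, and the remaining parts are $O(e^{-cn})$ by \eqref{decay}.

By Step 1 and a finite covering, a neighborhood of $\mathcal K$ can be steered to $(e,0)$ in bounded time. By \eqref{decay}, all the trajectories enter this neighborhood in bounded time. So every state of $\mathbb B\cup\iota\mathbb B$ can be steered to $(e,0)$ in time at most some $T_{\mathbb B}/2$. To join $U_0$ to $U_1$, steer $U_0$ to $(e,0)$, wait there as long as needed, and then reverse the trajectory from $\iota U_1$ to $(e,0)$.
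\end{proof}

\begin{proof}[Proof that {\rm(iii)} implies {\rm(i)}]
Let $\mathcal R_n$ be the set of states reached from $0$ in time at most $n$ with $\norm{h}_{L^2_{t,x}}\le n$. By Baire's theorem, some $\overline{\mathcal R_n}$ contains a ball, with center $U_*$ and radius $\delta>0$. The trajectories involved have bounded energy. By Duhamel's formula there is thus a compact set $\mathcal K\subset X$ such that
\[
\mathcal R_n\subset\{\mathcal Th:\norm{h}_{L^2_{t,x}}\le n\}+\mathcal K,\qquad\mathcal Th=\int_0^ne^{r\bA}(0,\one h(r))\,dr.
\]
Let $z$ solve $Pz=0$ with data $Z_0$. Taking inner products with $Z_0$ gives
\[
\delta\norm{Z_0}_X\le n\norm{\partial_tz}_{L^2((-n,0)\times\omega)}+\max_{U\in\mathcal K}\langle Z_0,U-U_*\rangle_X.
\]
Let $(v_k)$ be a weakly null sequence of unit vectors in $L^2(\M,\mathbb C)$. Apply the inequality to $z_k=\operatorname{Im}(L^{-1/2}e^{it\sqrt L}v_k)$, whose data are weakly null unit vectors of $X$. The last term tends to zero, and $|\partial_tz_k|\le|e^{it\sqrt L}v_k|$. By \eqref{sqrt},
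\[
\liminf_k\norm{e^{it\Delta_g}v_k}_{L^2((0,n)\times\omega)}\ge\delta/n.
\]
Lemma \ref{lem:cu} gives Assumption \ref{obs} with $T_0=n+1$.
\end{proof}

\begin{remark}\label{rk:bridge}
Continuity of $f'$ was used in this section only to obtain \eqref{strict}. Elsewhere it suffices that $f$ be continuous, and locally Lipschitz in $s$ uniformly in $x$. Consider the loaded suspension bridge nonlinearity $f(x,s)=k(x)\max(s,0)-b(x)$, with $k\ge0$ and $b$ continuous, and $b\ne0$ almost everywhere. An equilibrium $e$ belongs to $H^4$, so $Le=0$ almost everywhere on $\{e=0\}$. Since $Le=b$ there, this set has measure zero. Then \eqref{strict} holds with $q=k\mathbf 1_{\{e>0\}}$, and Theorem \ref{thm:control} remains true for this $f$.
\end{remark}

\subsection{Obstructions to controllability}
We use Kaplan's eigenfunction method \cite{Kap63}, with a compactly supported eigenfunction of a singular operator.

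\begin{proof}[Proof of Proposition \ref{prop:obstruction}]
\emph{Step 1. The test function.}
Take a small geodesic ball $B=B(x_0,r_0)\Subset\operatorname{Int}\M\setminus\overline\omega$. On $B$ put $\varrho=r_0^2-\operatorname{dist}(\cdot,x_0)^2$ and $q=\varrho^{-6}$. The form $\int_B(|\Delta_g\Phi|^2+(\beta+q)\Phi^2)$, on $\{\Phi\in H_0^2(B):q^{1/2}\Phi\in L^2\}$, defines a positive operator with compact resolvent. Let $\Phi\ne0$ be a real eigenfunction:
\begin{equation}\label{Phi}
(\Delta_g^2+\beta+q)\Phi=\lambda^2\Phi\quad\text{in }B,\qquad\lambda>0.
\end{equation}
Let $\chi\in C_c^\infty(\frac12,4)$ equal $1$ on $[1,2]$, and set $\chi_\epsilon=\chi(\varrho/\epsilon)$. Integration by parts and Young's inequality give
\[
\int_B\Delta_g\Phi\,\Delta_g(\chi_\epsilon^4\Phi)\ge-C\epsilon^{-4}\int_{\operatorname{supp}\chi_\epsilon}\Phi^2.
\]
Testing \eqref{Phi} against $\chi_\epsilon^4\Phi$, we deduce that
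\[
\int_{\{\epsilon<\varrho<2\epsilon\}}\Phi^2\le C\epsilon^2\int_{\{\epsilon/2<\varrho<4\epsilon\}}\Phi^2.
\]
By induction the left side is $O(\epsilon^n)$ for every $n$. Interior elliptic estimates for \eqref{Phi} lose only powers of $\varrho$. Hence all derivatives of $\Phi$ vanish to infinite order on $\partial B$, and its extension by zero is smooth on $\M$.

\smallskip\noindent\emph{Step 2. The nonlinearity.}
Let $\vartheta(r)=e^{-1/\sqrt r}$ for $r>0$, and $\vartheta(r)=0$ otherwise. The function
\[
f(x,s)=\vartheta(\Phi(x))(e^s-1)+\vartheta(-\Phi(x))(1-e^{-s})
\]
is smooth and defocusing. At points where $\Phi\ne0$, maximizing in $s$ gives
\[
\Phi\,(qs-f(x,s))\le|\Phi|\big(q\log q+q|\Phi|^{-1/2}+1\big).
\]
The right side is bounded on $B$, because $\Phi$ is flat on $\partial B$. For any controlled solution, the quantity $m(t)=\int_\M u(t)\Phi\,dx$ therefore satisfies
\[
m''+\lambda^2m=\int_B\Phi\,(qu-f(u))\,dx\le C_0,
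\]
where $C_0>0$ depends on neither the data nor the control.

If $U(0)=0$ and $T\le\pi/\lambda$, then
\[
m(T)=\int_0^T\frac{\sin\lambda(T-t)}{\lambda}\,(m''+\lambda^2m)(t)\,dt\le\frac{2C_0}{\lambda^2}.
\]
This proves (a). For the nonlinearity in (b), the same computation gives $m''-m\le C_0$. Then $n=m+m'+C_0$ satisfies $n'\le n$, so it remains negative if it is negative initially. At the zero state $n=C_0>0$, and (b) follows.
\end{proof}

\end{document}
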